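# Entropy and Image Size of Simultaneous Word Maps on Finite Simple Groups of Large Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tuple of words in a free group defines a map between powers of any finite group $\Gamma$. If the words lie in a subgroup of rank $\rho$, this map takes at most $|\Gamma|^\rho$ values. We show that, for the least such $\rho$, the exponent is asymptotically attained on all finite simple groups of growing rank $n$, even by the Shannon entropy of the value at a uniform input. The error in the exponent is $O(n^{-1/2})$, uniformly in the underlying field. We deduce the size of a typical fibre, and we characterize the tuples whose values equidistribute in the rank metric on finite classical groups.

## 1 Introduction

Word maps carry the algebra of a free group into other groups. A word in $k$ letters, such as a power or a commutator, can be evaluated at any $k$ elements of a group $\Gamma$, so $d$ words define a map $\Gamma^k\to\Gamma^d$. When $\Gamma$ is finite, one may ask how many values this map takes and how evenly it takes them.

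For one nontrivial word, Larsen (2004) proved that the image in a finite simple group has size $|\Gamma|^{1-o(1)}$. Schneider and Thom (2021) proved that it is metrically dense in symmetric and classical groups of large rank. Several words are harder to handle, because their joint distribution is no longer described by conjugacy classes. Puder and Parzanchevski (2015) showed that exact uniformity on all symmetric groups characterizes bases of free factors. Breuillard, Green, Guralnick and Tao (2012, Problem 2) asked which pairs of words give dominant maps on semisimple algebraic groups. We study the counterpart of that question at the precision of Larsen's theorem: what is the exponent of the image of an arbitrary tuple of words on a large finite simple group?

The strongest result we know of concerns permutations. Let $\rho$ be the least rank of a subgroup containing the words. The preprint *Polymatroids on Free Groups* (2026, Theorem 3.43) shows that the entropy of the word values in $S_n$ is $\rho\log n!-O(\sqrt n\log^2 n)$. It deduces a conjecture of Alekseev, Schneider and Thom (2025) on equidistribution in the Hamming metric. We know of no corresponding result for groups of Lie type over a fixed field, where dimension counts do not control the number of points as the rank grows.

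We determine the exponent for linear, unitary, symplectic and orthogonal groups over every finite field, and prove the analogous equidistribution theorem in the rank metric. The proof also covers permutations, where it removes one logarithm from the error. We have compared our results with the statement of that preprint's theorem but not with its proof, and we claim no priority for steps that concern permutations alone.

Section 2 states the results. Section 3 turns the condition on the words into an entropy inequality that holds in every finite group. Section 4 uses it to bound the entropy lost as the rank increases, and Section 5 treats equidistribution. Longer derivations are in the appendices.

### 1.1 Notation

Let $F$ be free on $x_1,\dots,x_k$, with $k\ge1$, and let $w=(w_1,\dots,w_d)$ be a tuple of reduced words. Put
$$\rho=\min\{\operatorname{rank}J:\ w_1,\dots,w_d\in J\le F\},\qquad L=k+\sum_j|w_j|.$$
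We identify $\sigma\in\Gamma^k$ with a homomorphism $F\to\Gamma$, and write $w(\sigma)=(\sigma(w_j))_j$. Finite groups act on the right. The letter $H$ denotes Shannon entropy. The letters $C,c$ denote positive absolute constants, which may change from line to line.

We use three kinds of towers $G_1\le G_2\le\cdots$. Each $G_n$ acts on a set $\Lambda_n$ of *labels*, which contains *standard labels* $p_1,\dots,p_n$. Let $K$ be a finite field.

| $G_n$ | $\Lambda_n$ | $p_j$ |
|---|---|---|
| $S_n$ | $\{1,\dots,n\}$ | $j$ |
| $\mathrm{GL}(V)$, where $V=K^n$ | $V\times V^*$ | $(e_j,e_j^*)$ |
| isometries of $V=V_0\perp P_1\perp\dots\perp P_n$ | $V\times V$ | $(e_j,f_j)$ |

In the last row, $V$ has a nondegenerate alternating or Hermitian form, or a quadratic form with nondegenerate polar form. The space $V_0$ is anisotropic, so $\dim V_0\le2$, and $(e_j,f_j)$ is a hyperbolic pair spanning $P_j$. We call the last two rows *classical*.

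Write $\Omega_n$ for the orbit of the standard labels. In every case $G_n$ is the stabilizer of $p_{n+1}$ in $G_{n+1}$.

For $n\ge5$, a *group of rank $n$* means $G_n$, its derived subgroup $G_n'$, or the simple group $G_n'/Z(G_n')$. This includes every nonabelian finite simple group other than the sporadic groups and groups of Lie type of bounded rank. Put $\ell_n=\log|\Lambda_n|$. The order formulas give $cn\ell_n\le\log|\Gamma|\le Cn\ell_n$ for every group $\Gamma$ of rank $n$.

## 2 Behavior of simultaneous word maps in large rank

### 2.1 Entropy, images and fibres

If the words lie in a subgroup of rank $\rho$, their values are determined by the values of $\rho$ generators. Our main result says that, to leading order, nothing else is lost.

**Theorem 1.** *Let $\Gamma$ be a group of rank $n$, let $\sigma$ be uniform in $\Gamma^k$, and put $\varepsilon=CL\sqrt{k/n}$ for a suitable absolute constant $C$. Then*
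$$(\rho-\varepsilon)\log|\Gamma|\ \le\ H(w(\sigma))\ \le\ \log|w(\Gamma^k)|\ \le\ \rho\log|\Gamma|.$$

The last two inequalities are immediate. The field may vary arbitrarily with $n$, and for fixed $k$ the words may have length $o(\sqrt n)$.

The theorem also gives the size of a typical fibre. Let
$$X=\log|w^{-1}(w(\sigma))|-(k-\rho)\log|\Gamma|.$$
Then $\mathbb EX\le\varepsilon\log|\Gamma|$ and $\mathbb Ee^{-X}=|w(\Gamma^k)|/|\Gamma|^\rho\le1$. Hence $\mathbb E|X|\le\varepsilon\log|\Gamma|+2$. For fixed words, the fibre through a random point therefore has size $|\Gamma|^{k-\rho+o(1)}$ with probability tending to one.

### 2.2 Equidistribution

For a classical group $\Gamma\le\mathrm{GL}(V)$, give $\Gamma^d$ the metric $\max_j\operatorname{rank}(g_j-h_j)/\dim V$. Let $W_1$ be the associated Kantorovich–Rubinstein distance, that is, the least expected distance under a coupling.

**Theorem 2.** *Let $\Gamma$ be a classical group $G_n$ or $G_n'$, with $n\ge5$. Let $\nu$ be the law of $w(\sigma)$ and $\nu_0$ the uniform law on $\Gamma^d$. If $\rho=d$, then $W_1(\nu,\nu_0)\le C\sqrt\varepsilon$. If $\rho<d$, then $W_1(\nu,\nu_0)\ge c/d$.*

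Thus, when fixed words lie in no subgroup of rank below $d$, perturbations of expected rank $O(n^{3/4})$ make their values independent and uniform.

## 3 Structure of nonsingular tuples

### 3.1 Reduction to $k$ words

The Fox gradient $\nabla g\in(\mathbb QF)^k$ is defined by $g-1=\sum_i(\nabla g)_i(x_i-1)$. Let $\mathcal D\supset\mathbb QF$ be the Linnell division ring of $F$. We use two results of Jaikin-Zapirain (2024, Theorem 1.1, Corollary 1.2, and the remark after Corollary 1.5):

- The words lie in a subgroup of rank $\rho$, their $L^2$-closure, all of whose elements have gradients in the left $\mathcal D$-span of the $\nabla w_j$.
- If a finitely generated subgroup lies in no subgroup of smaller rank, the gradients of a basis of it are $\mathcal D$-independent.

Together these show that some $\rho$ of the $\nabla w_j$ are independent. Complete them to a basis of $\mathcal D^k$ using $k-\rho$ of the $\nabla x_i$. This gives a $k$-tuple of words $w'$ whose gradients form a basis, and we call such a tuple *nonsingular*. We have
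$$H(w(\sigma))\ge H(w'(\sigma))-(k-\rho)\log|\Gamma|=\rho\log|\Gamma|-H(\sigma\mid w'(\sigma)).$$

For the rest of Sections 3 and 4, we write $w$ for $w'$ and keep the original value of $L$. To prove Theorem 1, it suffices to show that
$$H(\sigma\mid w(\sigma))\le CL\sqrt{kn}\,\ell_n. \tag{1}$$

### 3.2 Heights

The Cayley tree of $F$ has an *edge* $(g,i)$ from $g$ to $gx_i$. We add a *chord* $(g,j)$ from $g$ to $gw_j$. The group $F$ acts on both by left multiplication.

**Lemma 3.** *There are a finite-index subgroup $F_1\le F$, a surjective homomorphism $\psi:F_1\to\mathbb Z$, an integer $\kappa$, and integer heights $\operatorname{ht}$ on the edges, such that:*

1. *$\operatorname{ht}(ge)=\psi(g)+\operatorname{ht}(e)$ for $g\in F_1$;*
2. *the ends of each edge $e$ are joined by a path of chords and of edges with heights in $(\operatorname{ht}(e),\operatorname{ht}(e)+\kappa]$.*

Informally, the chords allow us to recover each edge from higher ones. We derive this in Appendix A.1 from a theorem of Kielak (2020).

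### 3.3 A local entropy inequality

Let $B$ consist of $1$, the generators $x_i$, and all suffixes of the $w_j$. Put
$$b=|B|,\qquad E_i=\{g\in B: x_ig\in B\}.$$
The pairs $\{g,x_ig\}$ with $g\in E_i$ form a spanning tree of $B$. Thus $\sum_i|E_i|=b-1$. Also $k<b\le L+1$, and $1\in E_i$ for every $i$.

For a point $u$ and a set $A\subseteq B$, define the *pattern* $u^A=(u\sigma(g))_{g\in A}$.

**Lemma 4.** *Let a finite group $G$ act on a finite set $\Lambda$. Let $\sigma$ be any random element of $G^k$ for which $w(\sigma)$ is constant. Then*
$$\sum_{u\in\Lambda}H(u^B)\le\sum_{i=1}^k\sum_{u\in\Lambda}H(u^{E_i}).$$

The difference between the two sides is essentially the functional underlying the $f$-invariant of Bowen (2010). It is also a polymatroid Euler characteristic in the sense of Shomroni (2026), who proves a related gap theorem. Like Bowen, we interpret it by counting finite actions with prescribed patterns. We arrange those actions in a long cycle of layers, as in spatially coupled codes (Kudekar, Richardson and Urbanke, 2011), and recover them layer by layer using Lemma 3. The count is in Appendix A.2.

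## 4 Entropy under a change of rank

We compare consecutive groups in a tower, following the cavity scheme of Aizenman, Sims and Starr (2003). To control correlations we reveal a small amount of extra information, a device used by Montanari (2008).

### 4.1 Revealed labels

Let $\sigma$ be uniform in $G_n^k$. For $t<n$, put
$$\mathcal P_t=(w(\sigma),p_1^B,\dots,p_t^B),\qquad D(n,t)=H(\sigma\mid\mathcal P_t),$$
$$h_A(n,t)=H(p_{t+1}^A\mid\mathcal P_t),\qquad U(n,t)=\sum_ih_{E_i}(n,t).$$
Both $h_B(n,t)$ and $U(n,t)$ lie in $[0,b\ell_n]$.

Conjugation preserves the law of $\sigma$. Entropies of patterns conditional on $\mathcal P_t$ are therefore unchanged when all the labels involved are moved by an element fixing $p_1,\dots,p_t$.

In $S_n$, call a label $u$ *$t$-spanned* if $u\le t$, and *$t$-generic* otherwise. In the classical cases, project the two components of $u$ away from the first $t$ coordinates or hyperbolic planes. Call $u$ *$t$-spanned* if both projections vanish. Call it *$t$-generic* if they are both nonzero (for $\mathrm{GL}$) or linearly independent (for isometry groups). The pattern of a $t$-spanned label is determined by $\mathcal P_t$, by linearity in the classical cases.

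For $a\in\Omega_{n+1}$, let $\bar a\in\Lambda_n$ be its projection away from the last coordinate or plane. For permutations, put $\bar a=a$ if $a\le n$, and $\bar a=1$ otherwise.

The next lemma contains the geometry needed for the comparison. It is proved in Appendix B.1.

**Lemma 5.** *Let $n\ge6$ and $2\le t\le n/2$.*

*(a) For each $a\in\Omega_{n+1}$, some $\tau_a\in G_{n+1}$ sends $p_{n+1}$ to $a$ and commutes with every element fixing both $p_{n+1}$ and $a$.*

*(b) If $t+2k\le n$, any $k$ labels can be made simultaneously $(t+2k)$-spanned by an element of $G_n$ fixing $p_1,\dots,p_t$.*

*(c) A uniform label in $\Lambda_n$ fails to be $t$-generic with probability at most $Ct/n$. The same holds for $\bar a$ when $a$ is uniform in $\Omega_{n+1}$.*

*(d) If $u$ is $t$-generic and $A\subseteq B$, then*
$$h_A(n,t+2)\le H(u^A\mid\mathcal P_t)\le h_A(n,t-2).$$

Part (d) matters because classical groups have many orbits on labels. It lets us pass between orbits at the price of revealing two more labels, whatever the size of the field.

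Now let $4\le t\le n/2$. Apply Lemma 4 to $\Lambda_n$, conditionally on each value of $\mathcal P_{t-2}$, and average. Parts (c) and (d) give
$$h_B(n,t)\le U(n,t-4)+Cb\ell_n\,t/n. \tag{2}$$

### 4.2 Adding one label

**Lemma 6.** *If $t\ge4$ and $t+2k\le n/2$, then*
$$D(n+1,t)-D(n,t)\le U(n+1,t-4)-U(n,t+2k+2)+Cb\ell_{n+1}\frac{t+k}{n}.$$

*Proof.* Write $p=p_{n+1}$. Take $\sigma$ uniform in $G_n^k$ and, independently, $a=(a_1,\dots,a_k)$ uniform in $\Omega_{n+1}^k$. Put
$$\sigma^+(x_i)=\sigma(x_i)\tau_{a_i}.$$
Then $\sigma^+$ is uniform in $G_{n+1}^k$, and $p\sigma^+(x_i)=a_i$. Let $\mathcal P_t^+$ be the revealed data for $\sigma^+$, and put
$$Z=(p\sigma^+(g))_{g\in B},\qquad Z'=(a_i\sigma(g))_{i\le k,\ g\in E_i}.$$

We first show that $(\mathcal P_t^+,Z)$ determines $(\mathcal P_t,a,Z')$. The $a_i$ are entries of $Z$. Set $\Delta(g)=\sigma^+(g)^{-1}\sigma(g)$. Then
$$\Delta(x_ig)=\bigl(\sigma^+(g)^{-1}\tau_{a_i}^{-1}\sigma^+(g)\bigr)\,\Delta(g).$$
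By Lemma 5(a), the conjugate in parentheses is determined by $a_i$ and by the images of $p$ and $a_i$ under $\sigma^+(g)$. These images are $p\sigma^+(g)$ and $p\sigma^+(x_ig)$, which are entries of $Z$ when $g\in E_i$. Starting from $\Delta(1)=1$ and moving along the spanning tree of $B$, we find that $Z$ determines $\Delta(g)$ for every $g\in B$. The claim now follows from
$$\sigma(w_j)=\sigma^+(w_j)\Delta(w_j),\qquad p_l\sigma(g)=p_l\sigma^+(g)\Delta(g),\qquad a_i\sigma(g)=p\sigma^+(x_ig)\Delta(g).$$

Since $\sigma^+$ and $(\sigma,a)$ determine each other, the chain rule gives
$$\begin{aligned}D(n+1,t)&=H(Z\mid\mathcal P_t^+)+H(\sigma^+\mid\mathcal P_t^+,Z)\\&\le h_B(n+1,t)+H(\sigma\mid\mathcal P_t,a,Z')\\&=h_B(n+1,t)+D(n,t)-H(Z'\mid\mathcal P_t,a).\end{aligned} \tag{3}$$

It remains to bound the last entropy from below. Given $(\mathcal P_t,a)$, the $\sigma$-patterns of $a_i$ and $\bar a_i$ determine each other. Hence
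$$H(Z'\mid\mathcal P_t,a)\ge\sum_iH\bigl(\bar a_i^{E_i}\mid\mathcal P_t,a,(\bar a_l^B)_{l<i}\bigr).$$
In the $i$th term, use Lemma 5(b) to choose $\gamma$, depending only on $a_1,\dots,a_{i-1}$, that makes $\bar a_1,\dots,\bar a_{i-1}$ all $(t+2k)$-spanned. For each fixed $a$, conjugation by $\gamma$ and further conditioning bound this term below by
$$H\bigl((\bar a_i\gamma)^{E_i}\mid\mathcal P_{t+2k}\bigr).$$
The label $\bar a_i\gamma$ has the same law as $\bar a_i$. Parts (c) and (d) therefore give
$$H(Z'\mid\mathcal P_t,a)\ge U(n,t+2k+2)-Cb\ell_n(t+k)/n.$$
Substitute this bound, and (2) at rank $n+1$, into (3). ∎

### 4.3 Summing the increments

Let $N\ge200k$, $M=\lceil N/2\rceil$ and $T=\lceil\sqrt{kN}\rceil$. Then $2T+2k\le N/4$, so Lemma 6 applies whenever $M\le n<N$ and $T<t\le2T$. Sum it over this range.

The positive and negative $U$-terms run over two rectangles of indices, shifted by $1$ in one coordinate and by $2k+6$ in the other. At most $T+(2k+6)N$ positive terms fail to cancel, and each is at most $b\ell_N$. Dividing by $T$ gives
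$$\frac1T\sum_{T<t\le2T}\bigl(D(N,t)-D(M,t)\bigr)\le Cb\ell_N\Bigl(\frac{kN}{T}+T+k\Bigr)\le Cb\ell_N\sqrt{kN}.$$
We also have $D(M,t)\le D(M,0)$ and $D(N,0)\le D(N,t)+tb\ell_N$. Therefore
$$D(N,0)\le D(\lceil N/2\rceil,0)+Cb\ell_N\sqrt{kN}.$$

For $N<200k$, the trivial bound $D(N,0)\le k\log|G_N|\le CkN\ell_N$ is already at most $Cb\ell_N\sqrt{kN}$, because $k<b$. Iterating produces a geometric sum, which proves (1) for $\Gamma=G_n$.

### 4.4 Simple groups

The cosets of $G_n'$ in $G_n$ are distinguished by the sign, determinant, spinor norm or Dickson invariant. They thus have representatives supported on the first two points, coordinates or planes. Such a representative commutes with the stabilizer of $p_1,p_2$, so it has at most $|\Lambda_n|^2$ conjugates.

Write a uniform $\sigma\in G_n^k$ as $\sigma_i=s_i\theta_i$. Here $s$ is uniform in $(G_n')^k$, and $\theta$ is an independent tuple of representatives. Each $\sigma(w_j)$ equals $s(w_j)$ times $|w_j|$ conjugates of prescribed elements $\theta_i^{\pm1}$. Consequently
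$$H(s\mid w(s))=H(\sigma\mid w(s),\theta)\le H(\sigma\mid w(\sigma))+H(w(\sigma)\mid w(s),\theta)\le D(n,0)+2L\ell_n.$$
Passing to the quotient by the centre adds at most $k\log|Z(G_n')|\le k\ell_n$. This proves (1) for every group of rank $n$, and hence Theorem 1. ∎

## 5 Application to the rank metric

We return to the original $d$ words. Put $r=\dim V$ and $Q=|K|$. Theorem 1 allows an entropy deficit of order $r^{3/2}\log Q$, which is too large for the usual martingale concentration along the tower. We use the following stronger estimate, proved in Appendix B.2.

**Lemma 7.** *Let $\Gamma$ be as in Theorem 2. Every probability measure $\nu$ on $\Gamma^d$ satisfies*
$$W_1(\nu,\nu_0)\le\frac Cr\left(d+\frac{d\log|\Gamma|-H(\nu)}{\log Q}\right)^{1/2}.$$

*Proof of Theorem 2.* If $\rho=d$, Theorem 1 bounds the deficit by $\varepsilon r^2\log Q$. Since $d\le k\le C\varepsilon r^2$, Lemma 7 gives the first assertion.

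Suppose that $\rho<d$. At most $Q^{2\delta r^2}$ matrices have rank at most $\delta r$. The $\delta$-neighborhood of the image thus has at most $|\Gamma|^{d-1}Q^{2d\delta r^2}$ points. Since $\log|\Gamma|\ge cr^2\log Q$, this is at most half of $\Gamma^d$ when $\delta$ is a small absolute multiple of $1/d$. Hence $W_1(\nu,\nu_0)\ge\delta/2$. ∎

## 6 Discussion

On finite simple groups of large rank, the single integer $\rho$ governs the entropy, the image size and the typical fibre size of a tuple of words. The algebra of the words enters the estimate only through Lemma 4, which has no error term. This is why the final bound is linear in $L$, although we have no bound on the index of $F_1$ in Lemma 3.

The rank must grow. Consider the pair $(x,yxy^{-1})$, of the kind discussed by Breuillard et al. (2012). It has $\rho=2$, but its values are conjugate. On $\mathrm{GL}_n(q)$, with $n$ fixed and $q\to\infty$, its image has exponent $2-1/n$. The best uniform error in Theorem 1 therefore lies between the orders $n^{-1}$ and $n^{-1/2}$, and we do not determine it.

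Our results concern exponents and typical fibres. They do not decide exact dominance on algebraic groups. They also do not bound exceptional fibres, which can be much larger than typical ones, as the solutions of $x^2=1$ show.

## Appendix

## A Heights and the counting of actions

### A.1 Proof of Lemma 3

For a homomorphism $\psi:F_1\to\mathbb R$, the Novikov ring $\widehat{\mathbb QF_1}^{\psi}$ consists of the formal sums with only finitely many terms below each value of $\psi$.

Free groups are residually finite rationally solvable, so Kielak (2020, Theorem 5.2) gives the following. Suppose that a finite complex of finitely generated free $\mathbb QF$-modules becomes acyclic over $\mathcal D$. Then there are a finite-index subgroup $F_1$ and a nonempty open subset of $\operatorname{Hom}(F_1,\mathbb R)$ such that, for every $\psi$ in this subset, the complex becomes acyclic after applying $\widehat{\mathbb QF_1}^{\psi}\otimes_{\mathbb QF_1}-$.

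Apply this to the map $(\mathbb QF)^k\to(\mathbb QF)^k$ whose rows are the $\nabla w_j$. This map sends a chord to the path in the tree between its ends. Choose a nonzero rational $\psi$ in the open set, and rescale it to have image $\mathbb Z$. Choose representatives for the finitely many $F_1$-orbits of edges and chords, and give the $g$-translate of a representative the height $\psi(g)$.

By surjectivity over the Novikov ring, any edge $e$ is the image of a sum of chords with finitely many terms below each height. The edges in the image of a chord have heights within a fixed distance of that chord's height. Truncating the sum at a large enough height therefore gives a finite identity
$$e=(\text{image of a combination of chords})+(\text{combination of edges higher than }e).$$

Take boundaries. The difference of the ends of $e$ is a rational combination of boundaries of these chords and higher edges. The two ends thus lie in one component of the graph that these chords and edges form. There are finitely many orbits of edges, so one $\kappa$ works for all of them. ∎

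### A.2 Proof of Lemma 4

By continuity, we may assume that the law of $\sigma$ has rational probabilities. Write $w(\sigma)=(Y_1,\dots,Y_k)$. Take $u$ uniform in $\Lambda$, independently of $\sigma$. Let $\mu$ be the law of $\phi=u^B$, and let $\mu_i$ be the law of $\phi|_{E_i}$. Given $\sigma$, the point $u\sigma(x_i)$ is uniform. Hence $(\phi(x_ig))_{g\in E_i}$ also has law $\mu_i$.

Let $m$ be a multiple of all denominators, and let $N>\kappa$. Put $F_N=\psi^{-1}(N\mathbb Z)$, and let $\mathcal B=F_N\backslash F$. This set has $IN$ points, where $I=[F:F_1]$.

Fix a colouring $\chi:\mathcal B\times\{1,\dots,m\}\to\Lambda$ that uses all colours equally often in each fibre over $\mathcal B$. Let $\mathcal N$ be the number of right actions of $F$ on this set that cover the action on $\mathcal B$ and satisfy
$$\chi(vw_j)=\chi(v)Y_j\qquad\text{for all }v,j. \tag{4}$$
Put
$$R=\bigl((m/|\Lambda|)!\bigr)^{|\Lambda|},\qquad A=\prod_\phi(m\mu(\phi))!,\qquad A_i=\prod_\zeta(m\mu_i(\zeta))!.$$

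*Lower bound.* Assign to each point $v$ a pattern $\phi_v$ with $\phi_v(1)=\chi(v)$, so that the patterns have empirical law $\mu$ in each fibre. There are $R/A$ choices per fibre. For each fibre and each $i$, choose the bijection giving the action of $x_i$ so that
$$\phi_v(x_ig)=\phi_{vx_i}(g)\qquad(g\in E_i).$$
There are $A_i$ choices.

Since $B$ is closed under suffixes, induction on length gives $\phi_v(g)=\chi(vg)$ for all $g\in B$. Thus (4) holds, and the action determines the assigned patterns. It follows that
$$\mathcal N\ge\Bigl(\frac RA\prod_iA_i\Bigr)^{IN}.$$

*Upper bound.* By (4), there are at most $R$ possibilities for the action of each $w_j$ on each fibre. The edges of $\mathcal B$ have heights modulo $N$, with $kI$ edges in each residue class. Specify the bijections over $\kappa$ consecutive classes.

Lemma 3 expresses each bijection in the next lower class as a composition of known bijections and their inverses. Continuing around the cycle determines the whole action. Hence
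$$\mathcal N\le R^{kIN}(m!)^{kI\kappa}.$$

Compare the two bounds, take $IN$th roots, and let $N\to\infty$. This gives $\prod_iA_i\le AR^{k-1}$. Letting $m\to\infty$, Stirling's formula yields
$$H(\mu)-\log|\Lambda|\le\sum_i\bigl(H(\mu_i)-\log|\Lambda|\bigr).$$
Both $B$ and each $E_i$ contain $1$, and $\phi(1)=u$ is uniform. The differences above are therefore the averages over $u$ of $H(u^B)$ and $H(u^{E_i})$. ∎

## B Details for classical groups

### B.1 Proof of Lemma 5

For permutations, take $\tau_a$ to be the transposition of $n+1$ and $a$, or the identity if they coincide. The other assertions follow from symmetry and the fact that conditioning reduces entropy.

For isometry groups we use Witt's theorem: an isometry between subspaces extends to the whole space. We also use the fact that the independent vectors
$$z_j=e_j+\sum_{l\le j}\alpha_{jl}f_l\qquad(1\le j\le s) \tag{5}$$
realize any prescribed Gram data, that is, any admissible inner products and, in the orthogonal case, quadratic values. Indeed, $\alpha_{jl}$ sets the product of $z_l$ and $z_j$ for $l<j$, and $\alpha_{jj}$ sets the value on $z_j$. The Hermitian case uses surjectivity of the field trace.

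**(a)** For an isometry group, let $W$ be the span of the four vectors in $p_{n+1}$ and $a$. Send $p_{n+1}$ to $a$, and fix $W^\perp$ pointwise. This is an isometry between subspaces, because both pairs span nondegenerate planes orthogonal to $W^\perp$. Extend it to $\tau$.

Then $\tau-1$ kills $W^\perp$ and has image in $W$. If an isometry $\gamma$ fixes both pairs, then $\gamma-1$ kills $W$ and has image in $W^\perp$. Both products of $\tau-1$ and $\gamma-1$ vanish, so $\tau$ and $\gamma$ commute.

For $\mathrm{GL}$, write the two labels as $(e,\xi)$ and $(v,\eta)$, where $\xi(e)=\eta(v)=1$. The space $W=\langle e,v\rangle$ is not a union of two proper subspaces. It therefore contains a vector $z$ with $\xi(z)\ne0$ and $\eta(z)=1$. Define
$$e\tau=v,\qquad x\tau=x-\eta(x)z\quad(x\in\ker\xi).$$
This maps $\ker\xi$ bijectively onto $\ker\eta$, so it is invertible and sends the first label to the second. The commutation argument above applies with $\ker\xi\cap\ker\eta$ in place of $W^\perp$.

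**(b)** Work in the complement of the first $t$ coordinates or planes. For an isometry group, the projected vectors span a space of dimension at most $2k$. By (5), this space embeds isometrically in the next $2k$ planes. Witt's theorem extends the embedding.

For $\mathrm{GL}$, choose a subspace of codimension $2k$ that is killed by the $k$ projected covectors and meets the span of the $k$ projected vectors trivially. Choose a complement to it that contains those vectors. A basis adapted to this decomposition gives the required element.

**(c)** A uniform label fails to be $t$-generic with probability at most $2|K|^{1-n/2}$. Now prescribe the components of a label outside the first two planes or coordinates. By (5), or directly for $\mathrm{GL}$, we can complete them to an element of $\Omega_{n+1}$. Hence $|\Omega_{n+1}|\ge|K|^{-8}|\Lambda_{n+1}|$. The failure probability for $\bar a$ is thus at most $\min(1,2|K|^{9-n/2})\le C/n$.

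**(d)** By linearity, removing the components of a label along the first $t$ coordinates or planes does not change the entropy of its pattern given $\mathcal P_t$. Call a $t$-generic label with no such components *$t$-reduced*.

Suppose that $u$ is $(s+2)$-reduced and $u'$ is $s$-reduced. By (5), there is a label $z$, supported on planes $s+1$ and $s+2$, such that $u+z$ and $u'$ have the same Gram data. Both are independent pairs. Witt's theorem therefore maps one to the other while fixing $p_1,\dots,p_s$. The same holds for $\mathrm{GL}$, where the orbit of a nonzero vector and a nonzero covector is determined by their pairing. Thus
$$H(u^A\mid\mathcal P_{s+2})=H((u+z)^A\mid\mathcal P_{s+2})\le H((u+z)^A\mid\mathcal P_s)=H((u')^A\mid\mathcal P_s).$$

Given a $t$-reduced label $v$, apply this inequality with $(u,u',s)=(p_{t+3},v,t)$, and then with $(u,u',s)=(v,p_{t-1},t-2)$. These are the two required bounds. ∎

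### B.2 Proof of Lemma 7

We embed $\Gamma$ in a space $\mathcal X$ with an explicit spectrum, and use the polynomial method for distances in graphs (see van Dam and Haemers, 1995). Distances in this proof are not divided by $r$.

For $\mathrm{GL}$, let $\mathcal X$ be the space of all $r\times r$ matrices. Let $T$ be the Markov operator that adds the product of a uniform column and a uniform row. On an additive character of rank $j$, its eigenvalue is $\lambda_j=Q^{-j}$.

For an isometry group, give $V\oplus V$ the difference of the two forms. Let $\mathcal X$ be its dual polar graph, whose vertices are the maximal totally singular subspaces, and let $T$ be simple random walk. The distance between two vertices is the codimension of their intersection in either one. Sending an isometry to its graph thus preserves rank distance.

Put $[j]=(Q^j-1)/(Q-1)$. Let $\beta$ be $1$, $\frac12$ or $0$ in the symplectic, unitary or orthogonal case, respectively. Brouwer, Cohen and Neumaier (1989, Section 9.4) give the size and the eigenvalues:
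$$|\mathcal X|=\prod_{i=0}^{r-1}(Q^{i+\beta}+1),\qquad\lambda_j=\frac{Q^\beta[r-j]-[j]}{Q^\beta[r]}\quad(0\le j\le r).$$

In all cases, the order formulas give $|\mathcal X|/|\Gamma|\le Q^C$. The operator $T$ is self-adjoint and moves points by distance at most one. Its eigenvalue $\lambda_0=1$ is simple. With $u_j=\min(j,r-j)$, we have
$$\lambda_j\le Q^{-j},\qquad|\lambda_j|\le Q^{-u_j}.$$

For an integer $m\ge0$, put
$$J=\{1\le j\le r:u_j\le m\},\qquad P(x)=\prod_{j\in J}\frac{x-\lambda_j}{1-\lambda_j}.$$
Then $\deg P\le2m+1$ and $P(1)=1$. If $i\ge1$ lies outside $J$, then $r\ge2m+2$ and $|\lambda_i|\le Q^{-m-1}$. Hence
$$|P(\lambda_i)|\le\prod_{j\in J}Q^{-u_j}\frac{1+Q^{u_j-m-1}}{1-Q^{-j}}\le CQ^{-m^2/2}=:\eta.$$

Let $\pi$ be uniform on $\mathcal X^d$, with the maximum metric. Suppose that two sets $A,A'$ are at distance greater than $2m+1$. If $\eta\le1$, then $P(T)^{\otimes d}$ has norm at most $\eta$ on functions of mean zero. Thus
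$$0=\langle1_A,P(T)^{\otimes d}1_{A'}\rangle\ge\pi(A)\pi(A')-\eta\sqrt{\pi(A)\pi(A')}.$$
This gives $\pi(A)\pi(A')\le\eta^2$, which also holds trivially when $\eta>1$.

We pass from concentration to transport by duality, as in Bobkov and Götze (1999). Let $f$ be $1$-Lipschitz with $\pi$-median $f_0$, and put $\xi=\frac12\max(|f-f_0|-3,0)$. The bound just proved gives $\pi(\xi>s)\le CQ^{-s^2}$ for $s\ge0$. Hence $\mathbb E_\pi Q^{\xi^2/2}\le C$. The variational inequality for relative entropy now yields
$$\tfrac12\log Q\cdot\mathbb E_\nu\xi^2\le d\log|\mathcal X|-H(\nu)+C\le d\log|\Gamma|-H(\nu)+Cd\log Q.$$
It follows that
$$\mathbb E_\nu|f-f_0|\le C\left(d+\frac{d\log|\Gamma|-H(\nu)}{\log Q}\right)^{1/2}.$$

The same estimate holds for $\nu_0$, whose deficit is zero. Every $1$-Lipschitz function on $\Gamma^d$ extends to one on $\mathcal X^d$. Kantorovich–Rubinstein duality, followed by division by $r$, proves the lemma. ∎
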